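\documentclass[12pt]{amsart}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,margin=1.1in]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Or}{\mathrm{O}}
\newcommand{\PGO}{\mathrm{PGO}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\inte}{\operatorname{int}}

\title{Closing up hyperbolic ends and virtual geometric boundaries}
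\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which closed arithmetic hyperbolic $n$-manifolds virtually bound geometrically, when $n\not\equiv1 \pmod 4$ and the field of definition is not $\Q$: all of them do, except the exceptional ones in dimensions $3$ and $7$. The negative part comes from Borel regulators, and shows for instance that no finite cover of the Weeks manifold bounds geometrically. The positive part follows from a closing theorem valid in every dimension: a torsion-free convex cocompact group lies in a uniform lattice whenever it preserves an admissible quadratic form over a field $k\neq\Q$, has entries in a totally real extension of degree at most two, and satisfies an orientation condition.
\end{abstract}

\maketitle

\section{Introduction}

A closed oriented hyperbolic manifold $M$, possibly disconnected, \emph{bounds geometrically} if it is the oriented boundary of a complete, oriented, finite-volume hyperbolic manifold with totally geodesic boundary. We say that $M$ \emph{virtually bounds} if some finite cover, not necessarily connected and oriented by pull-back, bounds geometrically. In that case a connected finite cover of $M$ \emph{embeds geodesically}: it is an embedded totally geodesic hypersurface of a finite-volume hyperbolic manifold.

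Long and Reid used the $\eta$-invariant to show that many $3$-manifolds do not bound geometrically \cite{LR1}, and constructed geometric boundaries in all dimensions \cite{LR2}. Kolpakov, Reid and Slavich proved that arithmetic manifolds of simplest type embed geodesically, at worst after an abelian cover \cite{KRS}. Kolpakov, Riolo and Slavich extended the embedding theorem to glueings of such manifolds along totally geodesic hypersurfaces, and asked whether every hyperbolic manifold embeds virtually \cite[Section 5]{KRiS}.

These results leave out two of the three types of arithmetic manifolds (cf.\ \cite{BBKS}). Type I is the simplest type. Type II comes from skew-Hermitian forms over quaternion division algebras, and occurs in all odd dimensions. Type III consists of the trialitarian $7$-manifolds, and of the arithmetic $3$-manifolds whose invariant trace field is not stable under complex conjugation. A manifold of type II or III contains no closed totally geodesic hypersurface, and is not a hypersurface of any arithmetic manifold \cite[Section 2]{EM}. Our first result is the following.

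\begin{thm}\label{thm:arith}
Let $M$ be a closed oriented arithmetic hyperbolic $n$-manifold whose adjoint trace field is not $\Q$, and let $n\not\equiv1\pmod 4$. Then $M$ virtually bounds if and only if it is not of type III. When $n=3$, the cover that bounds can be chosen to be connected.
\end{thm}

For $n=3$ the hypothesis says that the invariant trace field is not imaginary quadratic. The obstruction holds without this hypothesis, and in dimension $3$ without arithmeticity.

\begin{thm}\label{thm:obstruction}
If a closed hyperbolic $3$-manifold virtually bounds, then its invariant trace field is stable under complex conjugation. No trialitarian $7$-manifold virtually bounds.
\end{thm}

Thus no finite cover of a closed $3$-manifold with invariant trace field of odd degree, such as the Weeks manifold, bounds geometrically. We know of no earlier example of a hyperbolic manifold with this property. The closest result is that of \cite{KRR}, which treats one-cusped manifolds of odd degree but not their covers.

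The positive part of Theorem \ref{thm:arith} requires a new construction of closed manifolds. Let $k\neq\Q$ be a totally real field, and $V$ an admissible quadratic space over $k$ of signature $(n,1)$, with $n\geq2$. Let $K$ be either $k$ or a totally real quadratic extension of $k$. We denote by $G_K(V)$ the group of elements of $\SO(V\otimes_k K)$ that preserve the future cone at each place of $K$ above the identity place of $k$. It has index at most four in $\SO(V\otimes_kK)$.

\begin{thm}\label{thm:closing}
Let $\Delta<G_K(V)$ be torsion-free and convex cocompact. Then every compact subset of $\Hy^n/\Delta$ embeds isometrically in a closed hyperbolic manifold $\Hy^n/\Lambda$ with $\Delta<\Lambda<G_K(V)$.
\end{thm}

Nothing is assumed about the integrality of $\Delta$, its cubulation, or its Galois conjugate over $k$. Theorem \ref{thm:closing} may be compared with Brooks' theorem \cite{Brooks}, which closes up convex cocompact $3$-manifolds after a small deformation, and with the inbreeding construction of \cite{Agol1,BT}.

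\begin{cor}\label{cor:embed}
Let $M=\Hy^n/\Gamma$ be closed, with $\Gamma<G_K(V)$. Then $M$ embeds geodesically in a closed orientable manifold, and some disjoint union of equally oriented copies of $M$ bounds geometrically a compact manifold.
\end{cor}

In particular, the manifolds of type II in Theorem \ref{thm:arith} virtually embed, necessarily in non-arithmetic manifolds. We do not settle the question of \cite{KRiS} in general; Section \ref{sec:open} lists the cases that remain.

\subsection*{On the proof}

An end of $\Hy^n/\Delta$ is described by its conformal boundary $N$. We cut a neighbourhood of $N$ into polyhedra defined over $k$, and replace each face by a compact manifold, in order of dimension. When $K\neq k$, the polyhedra come from a piecewise isometric map that intertwines the holonomy of $N$ with its Galois conjugate. We build this map by an arithmetic version of Brehm's extension procedure \cite{Brehm}.

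The compact faces are cut out of arithmetic manifolds along hypersurfaces, as in \cite{GPS,CD}, but here the hypersurfaces meet at arbitrary angles. A piece containing a given corner then contains the supplementary corners too, and these must also be glued. So we add to $N$ some subdivided spheres, until each local pattern occurs equally often at all points of the subspace that carries it. This is possible because the fundamental class of $N$ vanishes in the rational homology of $G_K(V)$, by a theorem of Borel and Yang. A similar balancing condition appears in Gaifullin's work on prescribed vertex links \cite{Gai}. The pieces are then assembled with the colouring and virtual glueing technique of Agol \cite{Agol2}, which rests on the work of Wise \cite{Wise}. Finally, the spheres are capped off with balls.

Theorem \ref{thm:obstruction} is much shorter: we evaluate a Borel class on the Galois conjugates of the holonomy. In dimension $3$ this is close in spirit to the study of complex conjugation on the Bloch group by Neumann and Yang \cite{NY}.

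\subsection*{Structure of the paper}

Section \ref{sec:prelim} collects the tools and states Theorem \ref{thm:filling}, from which the positive results follow. Section \ref{sec:cut} cuts an end into rational pieces, and Section \ref{sec:fill} proves Theorem \ref{thm:filling} for $K=k$. The quadratic case and the applications are in Section \ref{sec:proofs}. Theorem \ref{thm:obstruction} is proved in Section \ref{sec:not}, independently of the rest.

\section{Preliminaries}\label{sec:prelim}

\subsection{Rational subspaces}

The word \emph{rational} always means defined over $k$, and a subscript $\R$ denotes extension of scalars along the identity embedding. A quadratic space $L$ over $k$ is \emph{admissible} if $L_\R$ has signature $(d,1)$, with $d\geq1$, and $L$ is positive definite at the other real places. As $k\neq\Q$, such a space is anisotropic. So its rational subspaces are non-degenerate, and each of them is admissible as soon as its real span contains a null vector. In other words, rational subspaces meet the sphere at infinity transversely.

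We write $\Hy(L)$ for the hyperbolic space of $L$, and $Q(L)$ for its sphere of future null rays. We put $Q=Q(V)$, and do not distinguish a set of rays from the corresponding cone. The group $\Or^+(L)$ of rational isometries preserving the future cone is extended by the identity on $L^\perp$ to any larger space. The \emph{hull} $L(u)$ of a real vector $u$ is the smallest rational subspace whose real span contains $u$. The points with hull $L$ are dense in $Q(L)$.

\begin{lemma}\label{lem:BY}
We have $H_{n-1}(G_K(V);\Q)=0$.
\end{lemma}

\begin{proof}
By \cite[Theorem 2.1]{BY}, the real cohomology of the group of rational points of a simply connected almost simple group over a number field is the continuous cohomology of its group of archimedean points. For $\Spin(V\otimes K)$ the latter is the cohomology of the compact dual $(S^n)^{[K:k]}$, which vanishes in degree $n-1$. The map $\Spin(V\otimes K)\to G_K(V)$ has finite kernel, and its cokernel is abelian of exponent two. Hence it is onto in rational homology.
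\end{proof}

\subsection{Ends and surgery}\label{sec:surgery}

Let $G=G_K(V)$, and let $N$ be a closed manifold with a $(G,Q)$-structure. It may be disconnected, and its holonomy need not be discrete. Since $G$ acts on the sphere of all rays of $V_\R$, the manifold $N$ is a hypersurface in a manifold $\widehat N$ modelled on that sphere, which is unique near $N$. One side of $N$ is hyperbolic. A \emph{collar} of $N$ is a compact product neighbourhood $C$ of $N$ in this side; let $\partial_0C$ be the part of its boundary other than $N$.

A \emph{filling} of $C$ is a compact $(G,\Hy^n)$-manifold $W$, together with an isomorphism between a neighbourhood of $\partial W$ and a neighbourhood of $\partial_0C$ in $r\geq1$ disjoint copies of $C$. Thus $W$ can be substituted for these $r$ collars.

\begin{thm}\label{thm:filling}
Every collar of a closed $(G,Q)$-manifold has a filling.
\end{thm}

Fillings can also be substituted in positive codimension. Let $L\subset V_\R$ have signature $(d,1)$. Orthogonal projection identifies $\overline\Hy{}^n\smallsetminus Q(L)$ with $\Hy(L)\times D$, where $D$ is a closed $(n-d)$-ball on which the isometries of $L$ act trivially. Let $\overline M$ be a manifold modelled on $\overline\Hy{}^n$, and $F$ a closed submanifold of its ideal boundary. Suppose that $F$ is covered by charts that send it to $Q(L)$, with coordinate changes that preserve $L$ and fix $L^\perp$ pointwise.

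For a small collar $C$ of $F$, the set $F\cup((C\smallsetminus F)\times D)$ is then an arbitrarily small neighbourhood of $F$ in $\overline M$. Given a filling $W$ of $C$, we remove this neighbourhood from $r$ copies of $\overline M$ and insert $W\times D$. We call this a \emph{surgery} along $F$. The result is again modelled on $\overline\Hy{}^n$, and a compact ideal boundary stays compact. Any decomposition that near $F$ is the product of $C$ with a fan in $D$ extends over $W\times D$.

\subsection{Separability and glueing}

Uniform arithmetic lattices of simplest type are virtually compact special, and their convex cocompact subgroups are separable \cite{BHW,HW}. Those subgroups are virtually compact special as well.

Let $Y\subset Z$ be compact polyhedra, possibly disconnected. We call the pair $(Z,Y)$ \emph{good} if, for each component of $Z$:
\begin{enumerate}
\item the fundamental group is hyperbolic and virtually compact special;
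\item the components of $Y$ in it are $\pi_1$-injective, with quasiconvex image;
\item no element of infinite order preserves two distinct lifts of components of $Y$ to the universal cover.
\end{enumerate}
Finite covers of good pairs are good. We use two results of Wise.

The first is the malnormal special quotient theorem \cite{Wise,AGM}. Combined with \cite{Osin} and residual finiteness, it gives the following. If $(Z,Y)$ is good, then the components $Y_i$ of $Y$ have finite-index subgroups $P_i<\pi_1Y_i$ such that, for any finite-index normal subgroups $N_i\lhd\pi_1Y_i$ contained in $P_i$, some finite cover of $Z$ induces over each $Y_i$ only copies of the cover defined by $N_i$.

The second is that a hyperbolic group is virtually compact special if it splits as a finite graph of virtually compact special groups with quasiconvex edge groups \cite[Chapter 13]{Wise}.

The next lemma is a variant of the virtual glueing theorem of \cite{Agol2}. Primes denote preimages.

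\begin{lemma}\label{lem:glue}
Let $(Z,Y)$ and $(S,\partial S)$ be good, and let $Y\to\partial S$ be a finite covering of constant degree. There are finite covers $Z'\to Z$ and $S'\to S$, each of constant degree, such that $Y'$ and $\partial S'$ are isomorphic covers of $\partial S$. Let $Z''=Z'\cup_{Y'}S'$. If $(Z,Y_1)$ is good, then so is $(Z'',Y_1')$. If moreover $Y\subset Y_1$, then $(Z'',Y_1'\cup S')$ is good.
\end{lemma}

\begin{proof}
For each component of $\partial S$ choose a regular cover so deep that it covers every component of $Y$ above it, and that Wise's theorem applies to it in both pairs. We obtain covers of $Z$ and $S$ that induce only these regular covers. After taking disjoint copies to equalise the degrees, we can match the components.

The space $Z''$ is a graph of spaces whose edge groups are almost malnormal and quasiconvex in the vertex groups. So its fundamental groups are hyperbolic \cite{BF}, the vertex groups are quasiconvex \cite{Kap}, and (1) holds. An element $g$ of infinite order cannot fix two edges at an $S'$-vertex of the Bass--Serre tree. Hence it fixes at most one $Z'$-vertex, and $(Z'',Y_1')$ is good.

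Now let $Y\subset Y_1$. Then $Y_2=Y_1'\cup S'$ is a graph of spaces with the same edge spaces as $Z''$, and its vertex spaces are $\pi_1$-injective in those of $Z''$. So $Y_2$ is $\pi_1$-injective. Each lift $\widetilde Y$ of a component of $Y_2$ spans a subtree. It contains the $S'$-vertex spaces and the edge spaces of that subtree, and meets each of its $Z'$-vertex spaces in a single lift of a component of $Y_1'$. A geodesic between two points of $\widetilde Y$ crosses the intermediate edge spaces. This cuts it into segments with endpoints in a single vertex space of $\widetilde Y$, and these spaces are uniformly quasiconvex. So (2) holds.

Finally, let $g$ preserve two lifts. If they share an $S'$-vertex, they coincide. This happens when $g$ is hyperbolic on the tree, since both subtrees contain its axis. If $g$ is elliptic, it fixes a vertex in each subtree. Unless these are the same $S'$-vertex, it fixes a $Z'$-vertex in each subtree, and this must be the same vertex. The lifts then coincide by (3) for $(Z',Y_1')$.
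\end{proof}

\section{Cutting an end into rational pieces}\label{sec:cut}

In this section we show that a multiple of $N$ has the same local pieces as an integral combination of spheres. We first give a meaning to this statement.

\subsection{Foldings and sheets}

Let $R=V\otimes_kK$, regarded as a vector space over $k$. Suppose that $K=k(\sqrt a)\neq k$. The map $w\mapsto(w,\bar w)$ identifies $R_\R$ with $V_\R\oplus V_\R$, and
$$h\big((x,x'),(y,y')\big)=\big(\langle x,y\rangle-\langle x',y'\rangle\big)/\sqrt a$$
is a rational bilinear form of signature $(n+1,n+1)$.

A rational subspace $L\subset R$ is $h$-isotropic exactly when the product of $V\otimes K$ takes values in $k$ on $L$. In that case $L\cap\sqrt aL=0$, because $V\otimes K$ is anisotropic. So $L\otimes K$ embeds in $V\otimes K$. It follows that $L_\R$ is the graph of an isometry between subspaces of $V_\R$, and that $L$ is admissible if $L_\R$ contains a null vector.

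A \emph{folding} along a compact set $A\subset Q$ is a germ along $A$ of a continuous, positively homogeneous map $\tau$ from $V_\R$ to itself, with two properties: it sends $Q$ into $Q$, and its graph is locally a finite union of rational polyhedral cones with $h$-isotropic spans. The group $G$ acts on foldings by $\tau\mapsto\bar g\tau g^{-1}$. When $K=k$, we agree that there is only one folding, whose ``graph'' is $R_\R=V_\R$.

Let $\cT$ be a finite simplicial complex carrying a flat bundle with fibre $R$ and structure group $G$. Let $R_v$ be the fibre over a vertex $v$, and put
$$U=\bigoplus_{v\in\cT}R_v,\qquad U_\sigma=\bigoplus_{v\in\sigma}R_v$$
for each simplex $\sigma$. Trivialising the bundle over $\sigma$ and adding the coordinates gives a map $\pi_\sigma\colon U_\sigma\to R$, well defined up to $G$. We pull back by $\pi_\sigma$ the product and the future cone. These agree on $U_\sigma\cap U_{\sigma'}=U_{\sigma\cap\sigma'}$.

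A \emph{sheet} over $\sigma$ along $A$ is a germ along $A$ of a continuous homogeneous map $s$ from $V_\R$ to $(U_\sigma)_\R$, whose image is locally a finite union of rational polyhedral cones, and such that $\pi_\sigma s$ parametrises the graph of a folding. A \emph{realisation} of $N$ is an injective map from a neighbourhood of $N$ in $\widehat N$ to the rays of $U_\R$ which, in suitable charts, is locally a sheet. For example, a sheet along all of $Q$ is a realisation of $Q$.

The image of a realisation $s$ has a polyhedral tangent cone at each point. For a ray $u$ and a cone $T$ in $U_\R$, we put $\mu_s(u,T)=1$ if $u\in s(N)$ and the tangent cone at $u$ is $T$, and $\mu_s(u,T)=0$ otherwise.

\begin{prop}\label{prop:scissors}
For every closed $(G,Q)$-manifold $N$ there are a complex $\cT$, a realisation $s$ of $N$, sheets $s_1,\dots,s_m$ along $Q$, each over a single simplex, and integers $r>0$ and $c_i$, such that
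\begin{equation}\label{eq:scissors}
r\,\mu_s=\sum_i c_i\,\mu_{s_i}.
\end{equation}
\end{prop}

For $K\neq k$ we need to extend foldings. Fix a future timelike vector $o\in V$, and put $t(y)=-\langle y,o\rangle$. The \emph{size} of a folding along $A$ is the maximum of $t(\tau y)/t(y)$ on $A$. The folding is \emph{short} if $h\leq0$ on all pairs of points of its graph over some neighbourhood of $A$.

A \emph{small sequence} along $A$ is a sequence of short foldings along one fixed compact neighbourhood of $A$ in $Q$, whose sizes tend to zero. Two small sequences \emph{agree} along $A$ if they eventually coincide along a fixed neighbourhood of $A$ in $Q$. These notions are $G$-invariant. The following lemma is proved in Section \ref{sec:brehm}.

\begin{lemma}\label{lem:fold}
Small sequences along $A_1$ and $A_2$ that agree along $A_1\cap A_2$ define a small sequence along $A_1\cup A_2$. Every small sequence, along a possibly empty compact set, extends to a small sequence along $Q$.
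\end{lemma}

\subsection{Proof of Proposition \ref{prop:scissors}}

By Lemma \ref{lem:BY}, a smooth triangulation of $N$ is contained in a finite complex $\cK$ such that the flat bundle extends over $\cK$, and $r[N]=\partial b$ for an integral $n$-chain $b$ in $\cK$ and some $r>0$. Let $\omega$ be a future timelike section of the associated $V_\R$-bundle over $\cK$, smooth on $N$. Let $\xi$ be a smooth future null section over $N$ that represents the developing map.

On the subcomplex $(\cK\times\{0,1\})\cup(N\times[0,1])$ of $\cK\times[0,1]$, consider the section equal to $\omega$ at time $0$, to $-\omega$ at time $1$, and to
$$4\lambda(1-\lambda)\,\xi+(1-2\lambda)\,\omega$$
on $N\times\{\lambda\}$. It meets $Q$ only along $N\times\{1/2\}$, and it identifies a neighbourhood of this set with a neighbourhood of $N$ in $\widehat N$. On a suitable fine subdivision, the section can be replaced by a simplexwise linear one that is close to it, and $C^1$-close on $N\times[0,1]$ \cite[Sections 8--9]{Mun}. The simplices that meet $Q$ then triangulate a neighbourhood of $N$ in $\widehat N$, and we may assume that the stars of their vertices lie in charts.

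Extend the subdivision to a triangulation $\cT$ of $\cK\times[0,1]$. Assign arbitrary vectors to the remaining vertices, and perturb so that any $n+1$ or fewer vertices of a simplex are linearly independent. Each simplex $\sigma$ now spans a cone $|\sigma|\subset V_\R$.

\smallskip\emph{Choice of sheets.} We choose a sheet $s_\sigma$ over $\sigma$ along $|\sigma|\cap Q$ for each simplex of dimension at most $n$, so that it extends those of the faces of $\sigma$. If $K\neq k$, we first choose compatible small sequences by induction on the dimension, using Lemma \ref{lem:fold}, and take their $j$-th terms for a large $j$.

Given the foldings, the sheets over $\sigma$ form an affine space under the rational piecewise linear maps from the graph to $\ker\pi_\sigma$. A germ of such a map along a compact set always extends: choose a rational simplicial fan in which the map is linear on the cones of a subfan covering a neighbourhood of that set, and send the remaining rays to zero. So the sheets too can be chosen by induction.

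The sheets of the simplices near $N$ fit together into a map $s$. If $s(x)=s(y)$, then $x$ and $y$ lie in simplices with a common vertex and have the same image in a chart around its star. Hence $s$ is injective, and is a realisation of $N$.

\smallskip\emph{Counting.} For an oriented $n$-simplex $\sigma$, define $\mu_\sigma(u,T)$ as follows. If $s_\sigma(x)=u$ for some $x\in|\sigma|\cap Q$, with tangent cone $T$, it is the Lebesgue density of $|\sigma|\cap Q$ in $Q$ at $x$, multiplied by the sign of the determinant of the vertices. Otherwise it is zero. Densities of semi-algebraic sets exist and are conformally invariant, so this is well defined. Extend $\mu$ linearly to $n$-chains. On the boundary of $b\times[0,1]$ it takes the value $\pm r\mu_s$. It therefore suffices to express $\mu_{\partial\delta}$ by sheets along $Q$, for each $(n+1)$-simplex $\delta$.

The vertices of $\delta$ satisfy a single relation $\sum a_iv_i=0$, with all $a_i\neq0$. Say that some $a_i$ is positive. The facets opposite to the $v_i$ with $a_i>0$ triangulate $|\delta|$. If there are no other facets, then $|\delta|=V_\R$, their sheets form one sheet $s_+$ along $Q$, and $\mu_{\partial\delta}=\pm\mu_{s_+}$.

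Otherwise the remaining facets give a second triangulation of $|\delta|$, with the opposite sign, which agrees with the first on the boundary of $|\delta|$. We get two sheets $s_\pm$ over $\delta$ along $|\delta|\cap Q$ that agree along this boundary. Extend $s_+$ to $Q$ as above, the necessary small sequence having been extended before $j$ was fixed. Extend $s_-$ by the same map. Then $\mu_{\partial\delta}=\pm(\mu_{s_+}-\mu_{s_-})$, and the proof is complete. \qed

\subsection{Strata}\label{sec:strata}

Let $\cN$ be a finite disjoint union of manifolds with realisations in $U$. Each of these manifolds has a compact neighbourhood whose image is a finite union of rational cones of dimension $n+1$. Choose a finite set $\cA$ of rational hyperplanes of $U$ such that all these cones are unions of \emph{cells}, that is, of relatively open faces of the arrangement $\cA$. A \emph{stratum} is a non-empty preimage of a cell in one of the manifolds that form $\cN$.

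Along a stratum, the tangent cone $T$ is constant, and the span $L$ of the cell is admissible. The cone $T$ is invariant under translation by $L_\R$. The hyperplanes of $\cA$ that contain $L$ cut it into cells, and exhibit it as the orthogonal product of $L_\R$ with a Euclidean fan. The group $\Or^+(L)$ acts on $T$, preserving each cell. In a chart given by $\pi_\sigma$, it acts by isometries of $V\otimes K$ that preserve the future cone at the places above the identity.

\subsection{Proof of Lemma \ref{lem:fold}}\label{sec:brehm}

Let the two sequences coincide along an open set $O\supset A_1\cap A_2$ of $Q$ that lies in both domains. Choose small compact neighbourhoods $A_i'$ of $A_i$ with $A_1'\cap A_2'\subset O$, and glue. Shortness needs to be checked only near pairs $x\in A_1'\smallsetminus O$ and $y\in A_2'\smallsetminus O$. These sets are compact and disjoint. So $\langle x,y\rangle/t(x)t(y)$ is bounded above by a negative constant, whereas $\langle\tau_jx,\tau_jy\rangle/t(x)t(y)$ tends to zero uniformly. Thus $h<0$ on such pairs for large $j$.

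For the second assertion, we extend a short folding $\tau$ along $A$, of size less than $\varepsilon<1$, to a short folding along $Q$ of size less than $2\varepsilon$.

\smallskip\emph{Adding one point.} In suitable real coordinates $h=\alpha\cdot\alpha'-\beta\cdot\beta'$, and the isotropic rays form $S^n\times S^n$. A set of isotropic rays on whose pairs $h\leq0$ is the graph of a $1$-Lipschitz map from a subset of $S^n$ to $S^n$. Call it a \emph{rational sphere} if the subset is all of $S^n$ and the graph is a finite union of rational cones with isotropic spans. A rational sphere $\Sigma$ contains every isotropic vector $z$ with $h(z,\Sigma)\leq0$.

Let $p=(\alpha_0,\beta_0)$ be rational and isotropic, with $-p\notin\Sigma$. Following Brehm \cite{Brehm}, put
$$\Sigma_p=\{z\in\Sigma: h(z,p)\leq0\}\ \cup\ \{z+\lambda p: z\in\Sigma,\ h(z,p)=0,\ \lambda\geq0\},$$
where $z=0$ is allowed. This is a finite union of rational cones with isotropic spans, and $h\leq0$ on its pairs. It projects onto $S^n$. Indeed, $p$ lies over $\alpha_0$. The function $h(\cdot,p)$ on $\Sigma$ is negative over $-\alpha_0$, because $-p\notin\Sigma$. If it is positive over some $\alpha\neq\alpha_0$, then it vanishes over a point of the arc from $\alpha$ to $-\alpha_0$, and $\alpha$ is a positive combination of that point and $\alpha_0$. So $\Sigma_p$ is a rational sphere containing $p$.

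\smallskip\emph{The points to be added.} Let $x$ range over the sphere of radius $\log(1/\varepsilon)$ about $o$ in the hyperboloid through $o$. For $y\in Q$, the minimum of $-\langle x,y\rangle$ is $\varepsilon t(y)$. Choose finitely many $x$ such that the minimum over them is less than $\frac32\varepsilon t(y)$ for every $y$.

The vectors $(x,o)$ and $p_0=(o,o)$ are isotropic. They have strictly negative $h$-product with each other, and with the graph of $\tau$ over $A$. Rational points are dense in the isotropic cone of $h$, so we may replace the $(x,o)$ by very close rational isotropic vectors. Add to this list the generators of finitely many rational isotropic cones whose union is the graph of $\tau$ over a small neighbourhood of $A$. Then $h\leq0$ on all pairs in the list, and $h(p_0,p)<0$ for all $p\neq p_0$ in it.

Start with the rational sphere given by the diagonal, which contains $p_0$, and add the other vectors one at a time. The presence of $p_0$ guarantees that $-p\notin\Sigma$ at each step, and earlier vectors are never removed. The final sphere $\Sigma$ contains the whole list, and hence the graph of $\tau$ near $A$.

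\smallskip\emph{The new folding.} Each cone of $\Sigma$ lies in the graph of a linear isometry. Consider the open set of $(x,x')\in\Sigma$ with $x$ and $x'$ future timelike; it contains $p_0$. Its projection $(x,x')\mapsto x$ to $\Hy^n$ is injective because $h\leq0$. The projection is also proper, and it is open by invariance of domain. So it is a homeomorphism.

At a point $z\in\Sigma$ with future null components, the tangent cone of $\Sigma$ is the same as at nearby points of $L(z)_\R$, some of which are future timelike. Hence the projection is a local homeomorphism at $z$ too. It follows that $\Sigma$ contains the graph of a map defined near $\overline\Hy{}^n$. This is a short folding along $Q$ that extends $\tau$. For the unperturbed $(x,o)$, the inequality $h\leq0$ reads $t(\tau y)\leq-\langle x,y\rangle$. So the size is less than $2\varepsilon$ if the perturbation was small enough. \qed

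\section{Filling rational ends}\label{sec:fill}

In this section we prove Theorem \ref{thm:filling} for $K=k$, assuming a lemma on arithmetic manifolds whose proof is given in Section \ref{sec:models}. Here a sheet over $\sigma$ is simply a rational piecewise linear section of $\pi_\sigma$.

\subsection{Balanced families}

A finite family of realisations is \emph{balanced} if the sum $\mu$ of their counting functions satisfies $\mu(u,T)=\mu(u',T)$ whenever $u$ and $u'$ are future null rays with the same hull.

\begin{lemma}\label{lem:balanced}
Every sheet along $Q$ over a simplex $\sigma$ belongs to a balanced family of such sheets.
\end{lemma}

\begin{proof}
Consider continuous, homogeneous, rational piecewise linear maps $\phi$ defined on $V_\R$. The tangent map $T_x\phi$ is the piecewise linear map that agrees with $\phi$ near $x$ and is additive along $x$. It is rational and linear on $L(x)$. Call a finite family $\{\phi_i\}$ \emph{even} if the multiset $\{T_x\phi_i\}$ depends only on $L(x)$.

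A single linear map forms an even family. Products of even families are even, and so are their images under rational linear maps. If $\{\phi_i\}$ is an even family of real functions, then so is the family of all $\max(\phi_i,0)$ and $\min(\phi_i,0)$. Indeed, a tangent map $\psi$ contributes $\max(\psi,0)$ and $\min(\psi,0)$ if it vanishes on $L(x)$, and contributes $\psi$ and $0$ otherwise. So the functions that belong to an even family are closed under rational linear combinations and under maxima. Every piecewise linear function is a difference of two convex ones, and these are maxima of linear forms. Hence every $\phi$ belongs to an even family.

Extend the given sheet to $V_\R$, and write it as a linear section plus a map to $\ker\pi_\sigma$. We obtain an even family of sheets that contains it. Let $u,u'\in(U_\sigma)_\R$ be future null rays with the same hull $L$. Their images $x,x'$ under $\pi_\sigma$ both have hull $\pi_\sigma L$. A tangent map $\psi$ at $x$ sends $x$ to $u$ exactly when $\psi\pi_\sigma$ is the identity on $L$, and the same holds for $x'$ and $u'$. The tangent cone is the image of $\psi$. So the family is balanced.
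\end{proof}

In \eqref{eq:scissors}, move the terms with $c_i<0$ to the left. Complete each sheet remaining on the right to a balanced family, and add the same sheets on the left. The left-hand side now describes a balanced family $\cN$, which consists of $r$ copies of $N$ and some copies of $Q$.

\subsection{Proof of Theorem \ref{thm:filling} for $K=k$}

Stratify $\cN$ as in Section \ref{sec:strata}. Let $\cL$ be the set of intersections of hyperplanes of $\cA$ that are contained in the span of one of the chosen cones and contain a real null vector. These spaces are admissible. The \emph{chambers} of $L\in\cL$ are the cells that span $L$.

Let $\cX\subset U_\R$ be the union of the hyperboloids $\Hy(L)$, for $L\in\cL$, and let $B$ be its intersection with a large Euclidean ball. Each $B_L=B\cap\Hy(L)$ is compact and convex. We take $B$ so large that its interior meets every cell that meets $\cX$, and contains all the bounded intersections of cells with $\cX$. By transversality, the other cells that meet $\cX$ reach the sphere at infinity. We also ask that the preimage of $\cX\smallsetminus\inte B$ lie well inside the given collar of $N$. Let $\cN_B$ be the preimage of $\partial B$ under the realisations; it is a closed hypersurface near $\cN$.

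\begin{lemma}\label{lem:models}
There are closed manifolds $X_L=\Hy(L)/\Gamma_L$, for $L\in\cL$, with $\Gamma_L<\SO^+(L)$ and the following properties.
\begin{enumerate}
\item If $L'\subset L$, then $\Gamma_{L'}<\Gamma_L$, and $X_{L'}$ embeds in $X_L$.
\item The set $B_L$ embeds in $X_L$ and meets $X_{L'}$ in $B_{L'}$. Outside $\inte B_L$, the submanifolds $X_{L'}$ and $X_{L''}$ meet exactly in $X_{L'\cap L''}$, understood to be empty if $L'\cap L''\notin\cL$.
\item Let $S_L$ be $X_L\smallsetminus\inte B_L$ cut open along the hypersurfaces $X_{L'}$. Let $S_L^*$ be obtained from it by collapsing $\bar c\cap\partial B$ to a point, for each chamber $c$ of $L$. Then $(S_L^*,\partial S_L^*)$ is good.
\end{enumerate}
\end{lemma}

\emph{Colours.} Let $p$ be the number of strata of $\cN$. We take $p!$ copies of $\cN$, one for each bijective colouring of the strata with $p$ colours. The \emph{type} of a stratum is the triple $\theta=(L,T,\kappa)$, where $L$ and $T$ are as in Section \ref{sec:strata} and $\kappa$ is the induced colouring of the cells of $T$. Each cell $c$ of $T$ determines the type $\theta_c$ of a nearby stratum. Distinct cells have distinct colours, so they determine distinct types.

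Let $T$ have $q$ cells. Over a chamber of $L$ that meets $Q(L)$, there are $\mu(u,T)(p-q)!$ strata of type $\theta$, where $u$ is any null ray in the chamber. We may choose $u$ with hull $L$. As $\cN$ is balanced, we conclude that
\begin{equation}\label{eq:degree}
\text{the number of strata of type $\theta$ is the same over all these chambers.}
\end{equation}

\emph{A non-Hausdorff manifold.} For each type $\theta=(L,T,\kappa)$, let $\cE_\theta$ be a copy of the complement in $X_L$ of $\inte B_L$ and of all smaller $X_{L'}$. Let $\cE$ be the disjoint union of the sets $\cE_\theta$, with the following charts.

Lift a point of $\cE_\theta$ to $\Hy(L)$, and take a small neighbourhood of the lift in $T\cap\cX$. Send a point of this neighbourhood, lying in the cell $c$ of $T$, to its image in the manifold $X_{\operatorname{span}c}$. Discard it if the image is in $\inte B$; otherwise Lemma \ref{lem:models} allows us to regard it as a point of $\cE_{\theta_c}$. Two lifts differ by an element of $\Gamma_L$, which preserves each cell of $T$. So these charts make $\cE$ a possibly non-Hausdorff $(G,\Hy^n)$-manifold, whose boundary lies over $\partial B$. The outer side of each coloured copy of $\cN_B$ maps to $\cE$ by a local isomorphism.

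Number the types $\theta_1,\theta_2,\dots$ by non-decreasing dimension of $L$. Let $\cE_j$ be the closed subset $\partial\cE\cup\cE_{\theta_1}\cup\dots\cup\cE_{\theta_j}$. We construct compact Hausdorff spaces $Z_j$, with local homeomorphisms $Z_j\to\cE_j$, such that:
\begin{itemize}
\item[(a)] the preimage of $\partial\cE$ is a disjoint union of coloured copies of $\cN_B$, in which all colourings occur the same positive number of times;
\item[(b)] the pair $(Z_j^*,Y_\theta^*)$ is good for every $\theta=\theta_i$ with $i>j$.
\end{itemize}
Here $Y_\theta\subset Z_j$ is the preimage of the closure of $\cE_\theta$, and a star means that each copy of $\cN_B$ is collapsed to a point. This collapse removes the fundamental group of $N$, about which we know nothing. For $Z_0$ we take one copy of $\cN_B$ for each colouring.

\smallskip\emph{The inductive step.} Let $\theta=\theta_{j+1}=(L,T,\kappa)$. At a point of $Y_\theta$, exactly one cell $c$ of the local cone has type $\theta$. The image of the point in $X_L$, together with $c$, determines a point of $\partial S_L$. In a chart, both $Y_\theta$ and $\partial S_L$ are the relative boundary of $(\bar c\cap\cX)\smallsetminus\inte B$. So $Y_\theta\to\partial S_L$ is a local homeomorphism between compact Hausdorff spaces, and hence a finite covering.

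Every component of $\partial S_L$ meets $\partial B$. To see this, take a minimal $L'$ such that the component has points over $X_{L'}$, and use that $X_{L'}$ is connected and meets $B$. Near such a point the component contains part of $\partial B$ inside an open chamber of $L$. By \eqref{eq:degree} and (a), the covering therefore has constant degree.

Each copy of $\cN_B$ meets $Y_\theta$ in at most one set $\bar c\cap\partial B$, because each colour is used once. So the covering descends to $Y_\theta^*\to\partial S_L^*$. Apply Lemma \ref{lem:glue} to it, and pull the resulting covers back to covers $Z'\to Z_j$ and $S'\to S_L$. The first is trivial over each copy of $\cN_B$. Put $Z_{j+1}=Z'\cup S'$. In each chart, $S'$ supplies exactly the missing cell of type $\theta$. So $Z_{j+1}\to\cE_{j+1}$ is a local homeomorphism, and (a) holds.

Let $\eta$ be a later type. If $\eta=\theta_c$ for some $c$, then $Y_\theta\subset Y_\eta$, and the new $Y_\eta$ is $Y_\eta'\cup S'$. Otherwise the new $Y_\eta$ is $Y_\eta'$. In both cases (b) follows from Lemma \ref{lem:glue}.

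\smallskip
The last $Z_j$ is a compact $(G,\Hy^n)$-manifold which, near its boundary, is a union of copies of the outer side of $\cN_B$. The part of $\cN_B$ that comes from a copy of $Q$ bounds a compact region of $\Hy^n$, and we glue these regions in. To each remaining boundary component we attach the part of the given collar on its inner side. The result is a filling. \qed

\subsection{Proof of Lemma \ref{lem:models}}\label{sec:models}

Choose an $\mathcal O_k$-lattice $\Lambda\subset U$ such that the form is integral on every $\Lambda_L=\Lambda\cap L$. Let $\Lambda_L^\vee\subset L$ be the dual lattice, and put
$$\Gamma_L^0=\{\gamma\in\SO^+(L):(\gamma-1)\Lambda_L^\vee\subset3\Lambda_L\}.$$
This is a torsion-free uniform arithmetic lattice, infinite cyclic if $\dim L=2$. For $L'\subset L$, orthogonal projection sends $\Lambda_L^\vee$ into $\Lambda_{L'}^\vee$, so $\Gamma_{L'}^0<\Gamma_L^0$.

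Start with the compact manifolds $M_L=\overline\Hy(L)$, and close them up in order of dimension. Throughout, $M_L$ has holonomy in $\Gamma_L^0$, and the $M_{L'}$ inside it intersect as in (2).

When the turn of $L$ comes, all smaller $M_{L'}$ are closed manifolds. The interior of $M_L$ is the quotient of $\Hy(L)$ by a convex cocompact subgroup of $\Gamma_L^0$. Choose a large compact convex neighbourhood $C_L$ of its core that contains $B_L$ and all the smaller $M_{L'}$ in its interior. By separability, $C_L$ embeds in a finite cover $X_L$ of $\Hy(L)/\Gamma_L^0$. The rest of $X_L$ is a filling $W_L$, with $r=1$, of the collar outside $C_L$.

Use $W_L$ to perform surgery along the ideal boundary of $M_L$ in every $M_{L''}$ with $L''\supset L$. This ideal boundary is disjoint from each $M_{L'}$ with $L'\not\supset L$. So, if $C_L$ is large enough, the surgeries affect neither those submanifolds nor $B$, and the pattern of intersections is preserved. This proves (1) and (2).

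For (3), let a superscript $\circ$ denote cutting open along the hypersurfaces $M_{L'}$. If $\dim L=2$, we cut instead at the points $\Hy(L)\cap H$, for $H\in\cA$ not containing $L$. Let $A_L\subset M_L^\circ$ be the preimage of the union of $B_L$ and the smaller $M_{L'}$ closed so far. We claim that, until $L$ is closed, $A_L\hookrightarrow M_L^\circ$ is a homotopy equivalence.

Initially this holds because each chamber that meets $\Hy(L)$ meets both it and $B$ in non-empty convex sets. Up to homotopy, the surgery for $L'$ attaches to $M_L^\circ$ one copy of $W_{L'}$, along its boundary, for each chamber of the normal fan of $L'$ in $L$. It changes $A_L$ by first attaching the corresponding copies of $C_{L'}^\circ$ along $A_{L'}$, and then the same copies of $W_{L'}$. The first operation does not change the homotopy type, by the claim for $L'$. This proves the claim.

In particular, when $L$ is closed, $A_L\hookrightarrow C_L^\circ$ is a homotopy equivalence. Now $X_L^\circ$ is compact with locally convex boundary. So the fundamental groups of its components are convex cocompact subgroups of $\Gamma_L$. The submanifold $C_L^\circ\subset X_L^\circ$ is locally convex, and its lifts to a universal cover are disjoint closed convex sets. An isometry of infinite order that preserved two of them would have its axis in both. Hence $(X_L^\circ,A_L)$ is good.

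Finally, collapse each of the convex bodies $\bar c\cap B$ in $X_L^\circ$ to a point. This is a homotopy equivalence of pairs, and the result is $(S_L^*,\partial S_L^*)$ together with some isolated points. \qed

\section{Proofs of the main theorems}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:filling} for $K\neq k$}\label{sec:quadratic}

Move the negative terms of \eqref{eq:scissors} to the left. We get two families with the same counting function. The first consists of $r$ copies of $N$ and some spheres, and the second of spheres only. Stratify both with one arrangement $\cA$. Let $\overline M$ be the disjoint union of the given collar for each copy of $N$, and of a copy of $\overline\Hy{}^n$ for each sphere. Give the first family the standard orientation, and the second the opposite one.

Along a stratum with data $(L,T)$, the manifold has charts with values in $T$, whose coordinate changes lie in $\Or^+(L)$. These restrict to such charts for the adjacent strata. This description is preserved by a surgery whose filling is modelled on $(\Or^+(L),\Hy(L))$. We remove the strata by surgeries of this kind, in order of dimension.

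The strata of dimension zero consist of points, each the end of a geodesic ray. Since the counting functions agree, we can pair each such point of the first family with one of the second that has the same $(u,T)$. Truncate both rays at the same far rational point $x\in\Hy(L)$, and identify the two copies of $\{x\}\times D$. The new coordinate change is the reflection of $L$ that fixes $x$. The orientation extends, because the two families are oppositely oriented.

Suppose that all strata of dimension less than $d-1$ have been removed, where $d\geq2$. Each component $F$ of a stratum of dimension $d-1$ is now closed. It is oriented, since the ambient manifold is and its normal bundle is trivialised. So it has an $(\SO^+(L),Q(L))$-structure, with $L$ admissible over $k$. By Section \ref{sec:fill}, its collars have fillings. Take enough disjoint copies of the whole manifold, and perform surgery along all such $F$. The orientation extends again.

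After the step $d=n$, the ideal boundary is empty. We have a compact oriented hyperbolic manifold whose boundary consists of equally oriented copies of $\partial_0C$. By Section \ref{sec:strata}, the coordinate changes between its oriented charts lie in $G$. So it is a filling. \qed

\subsection{Proofs of Theorem \ref{thm:closing} and Corollary \ref{cor:embed}}

Assume that $\Hy^n/\Delta$ is not already closed, and let $N$ be its conformal boundary. Choose a collar whose complement is convex and contains the given compact set. Glue $r$ copies of this complement to a filling. A component of the result is the required closed manifold, and Theorem \ref{thm:closing} follows.

For the corollary, let $\Gamma$ act on $V\oplus\langle1\rangle$. The quotient of $\Hy^{n+1}$ is $M\times\R$, and Theorem \ref{thm:closing} embeds $M$ geodesically. If we fill only the end of $M\times[0,\infty)$, we obtain a compact oriented manifold bounded by $r$ copies of $M$. \qed

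\subsection{Proof of Theorem \ref{thm:arith}}

Manifolds of type III do not virtually bound, by Theorem \ref{thm:obstruction}. A lattice of type I has a finite-index subgroup in some $G_k(V)$, so Corollary \ref{cor:embed} applies to it. Type II occurs only for odd $n$, and is covered by the next lemma.

\begin{lemma}
Let $n\equiv3\pmod4$, and let $\Gamma$ be a lattice of type II defined over $k$. Then a finite-index subgroup of $\Gamma$ is conjugate into $G_K(V)$, for some admissible $V$ over $k$ and some totally real quadratic extension $K/k$.
\end{lemma}

\begin{proof}
The lattice comes from a central simple $k$-algebra $A$ of degree $n+1$ with an orthogonal involution. At the identity place this involution is adjoint to a form of signature $(n,1)$, and at the other real places to a definite form. As $4$ divides $n+1$, its discriminant $\delta$ is negative at the identity and positive at the other real places. So $V=\langle\delta,1,\dots,1\rangle$ is admissible and has the same discriminant.

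Therefore $A$, with its involution, is the twist of $\mathrm{End}(V)$ by a class $\zeta\in H^1(k,\PGO^+(V))$ \cite[Section 29.F]{KMRT}. At each real place the image of $\zeta$ in $H^1(\R,\PGO(V))$ is trivial. Since $V$ has reflections, $\zeta$ itself is trivial there. It is also trivial at all finite places outside a finite set $P$.

Put $E=k(\sqrt\delta)$. The centre of $\Spin(V)$ is the Weil restriction of $\mu_2$ from $E$ to $k$, again because $4$ divides $n+1$. By Kneser's theorem \cite[Theorem 6.4]{PR}, over a $p$-adic field $F\supset k$ the class $\zeta$ is trivial as soon as its image in the $2$-torsion of the Brauer group of $E\otimes F$ is.

Choose a totally positive non-square $a\in k$ such that neither $a$ nor $a\delta$ is a square in $k_v$, for all $v\in P$. Let $K=k(\sqrt a)$. For $v\in P$, tensoring with $K$ gives a quadratic extension of each factor of $E\otimes k_v$, and this kills the $2$-torsion of the Brauer group. So $\zeta$ is trivial at every place of $K$. By the Hasse principle for adjoint groups \cite[Theorem 6.22]{PR}, it is trivial over $K$.

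Thus a finite-index subgroup of $\Gamma$ is conjugate into $\PGO^+(V)(K)$. The multiplier maps it to $K^\times/K^{\times2}$, with finite image since $\Gamma$ is finitely generated. The kernel lies in $\SO(V\otimes K)/\{\pm1\}$, and a subgroup of index at most two in it lifts to $G_K(V)$.
\end{proof}

Closed hyperbolic $3$-manifold groups are large \cite{Agol2}. So the last assertion of Theorem \ref{thm:arith} follows from the next proposition.

\begin{prop}
Let $M$ be as in Corollary \ref{cor:embed}. If a finite-index subgroup of $\Gamma$ surjects onto a free group of rank two, then a connected finite cover of $M$ bounds geometrically.
\end{prop}

\begin{proof}
We may assume that $\Gamma$ itself surjects onto the free group on $x$ and $y$. Take a realisation of the ideal boundary $N\cong M$ of $M\times[0,\infty)$. Represent the surjection by a rational piecewise linear map from a neighbourhood of $N$ to a wedge of two circles. Let $\Sigma$ be the preimage of a generic rational point of the circle $x$. It is a co-oriented hypersurface, which we extend inwards to $M\times\{0\}$ as a product. After enlarging $\cA$, its intersection with $N$ is a union of strata.

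Take two oppositely oriented copies of the end. Perform the surgeries of Section \ref{sec:quadratic} only on the strata in $\Sigma$, pairing each point stratum with its twin. For some $r$, this modifies $r$ copies of the end with each orientation, within a small neighbourhood of $\Sigma$. It closes up the $2r$ copies of $\Sigma$ to a compact co-oriented hypersurface, whose boundary lies in the copies of $M\times\{0\}$. The same modification can be made wherever these $2r$ neighbourhoods occur disjointly.

Let $M_x$ and $M_y$ be the double covers given by the exponent sums of $x$ and $y$ modulo two. In each of them $\Sigma$ has two disjoint lifts $\Sigma_1$ and $\Sigma_2$. The class dual to $\Sigma_1-\Sigma_2$ is zero on $M_x$ and primitive on $M_y$.

Consider the manifolds $M'\times\R$, where $M'$ runs over $M_y$, $r-1$ copies of $M_x$, and $r$ copies of $-M_x$. Make the modification at their upper ends twice, once along the $\Sigma_1$ and once along the $\Sigma_2$. By Theorem \ref{thm:filling}, a large compact part of the result embeds in a closed oriented manifold. Cut the latter along the $2r$ hypersurfaces $M'\times\{0\}$, and call it $X$. The difference of the two compact hypersurfaces defines a class in $H^1(X;\Z)$. It is primitive on one boundary component, a copy of $M_y$, and zero on all the others.

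By Corollary \ref{cor:embed}, some number $d$ of copies of $M_y$ bounds a compact $W$. The boundary of the associated $d$-fold cyclic cover of $X$ consists of a connected cover of $M_y$, of $d$ copies of $M_y$ with the opposite orientation, and of oppositely oriented pairs of copies of $M_x$. Glue the pairs together, and cap off the $d$ copies with $\pm W$. Only the connected cover of $M_y$ remains.
\end{proof}

\section{Manifolds that do not bound geometrically}\label{sec:not}

\subsection{Proof of Theorem \ref{thm:obstruction}}

Let $Z$ be a closed oriented manifold of odd dimension $n$, and $\rho$ a complex linear representation of $\pi_1Z$. Choose a Hermitian metric on the flat bundle, given by a matrix $H$ in flat frames, and put
$$b(\rho)=\int_Z\tr\big((H^{-1}dH)^n\big).$$
The integrand is pulled back from a closed invariant form, which represents a multiple of the Borel class. So $b(\rho)$ does not depend on $H$, and is continuous in $\rho$. It is additive under direct sums, is multiplied by the degree under finite covers, and vanishes when $(Z,\rho)$ is a boundary.

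\begin{lemma}\label{lem:borel}
Let $n$ be odd, and let $M$ be a closed hyperbolic $n$-manifold with holonomy $\rho\colon\Gamma\to\SO^+(n,1)$. If $M$ virtually bounds, then $b(\sigma\circ\rho)=0$ for every field automorphism $\sigma$ of $\C$.
\end{lemma}

\begin{proof}
Let $W$ be bounded by a cover of $M$. Truncate its cusps, and apply $\sigma$ to its holonomy. On each geodesic boundary component, the holonomy of $W$ is conjugate to a restriction of $\rho\oplus1$. So these components contribute a positive multiple of $b(\sigma\circ\rho)$.

Each cusp section is finitely covered by a torus with unipotent holonomy, and $\sigma$ preserves unipotence. Such a representation has conjugates that tend to the trivial one, so it contributes zero. The sum of all the contributions vanishes.
\end{proof}

The conclusion of the lemma is unchanged by passing to finite covers.

\smallskip\emph{Dimension three.} Let $\ell$ be the invariant trace field. After passing to a cover, $\Gamma$ lifts to a representation $\lambda$ in $\mathrm{SL}_2(\C)$ with trace field $\ell$. Over $\C$ we have $\rho\cong\lambda\otimes\bar\lambda$. For a product metric on a tensor product, $H^{-1}dH=\alpha\otimes1+1\otimes\beta$. The two summands anticommute, and $\tr\,\alpha^2=\tr\,\beta^2=0$. So $b(\lambda_1\otimes\lambda_2)=2b(\lambda_1)+2b(\lambda_2)$ for representations of dimension two. For representations in $\mathrm{SL}_2(\C)$, the invariant $b$ is a fixed non-zero multiple of the volume. Lemma \ref{lem:borel} therefore gives
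$$\Vol(\sigma\circ\lambda)+\Vol(\sigma\circ\bar\lambda)=0.$$

Let $\sigma$ fix $\ell$ pointwise. Then $\sigma\circ\lambda$ is conjugate to $\lambda$, so $\Vol(\sigma\circ\bar\lambda)=-\Vol(M)$. The Gromov--Thurston--Goldman rigidity theorem \cite[Theorem 6.1]{Dun} says that a representation of extremal volume is discrete and faithful. With Mostow rigidity, it follows that $\sigma\circ\bar\lambda$ is conjugate to $\bar\lambda$ in $\mathrm{PSL}_2(\C)$. So $\sigma$ fixes the squares of the traces of $\bar\lambda$, and these generate $\bar\ell$. As this holds for every such $\sigma$, we get $\bar\ell\subset\ell$, and hence $\bar\ell=\ell$.

\smallskip\emph{Dimension seven.} After passing to a cover, $\Gamma<\mathbf G(k)$ for a simply connected trialitarian group $\mathbf G$ with $\mathbf G(\R)=\Spin(7,1)$. The Galois group of $k$ permutes transitively the three irreducible $8$-dimensional representations of $\mathbf G$. So, for some automorphism $\sigma$ of $\C$ over $k$, the representation $\sigma\circ\rho$ is the restriction to $\Gamma$ of a half-spin representation of $\Spin(7,1)$.

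Use a $\Spin(7,1)$-equivariant Hermitian metric over $\Hy^7$. At the base point, $H^{-1}dH$ is a non-zero multiple of $\sum_{i=1}^7e_0e_i\,dx_i$, where $e_0,\dots,e_7$ are the standard generators of the Clifford algebra. The seven elements $e_0e_i$ anticommute. Their product is $\pm e_0e_1\cdots e_7$, which acts on a half-spin representation as a non-zero scalar. Hence $b(\sigma\circ\rho)$ is a non-zero multiple of $\Vol(M)$, and $M$ does not virtually bound. \qed

\subsection{Remaining cases}\label{sec:open}

Theorem \ref{thm:arith} leaves open two families of closed arithmetic manifolds, both of type II. The first consists of those defined over $\Q$. There the manifolds $X_L$ may have cusps, and Lemma \ref{lem:models} fails. The second consists of those of dimension $n\equiv1\pmod4$. There the centre of the spin group has exponent four, and a quadratic extension need not trivialise $\zeta$. For type II in dimension $n\geq7$, we also do not know whether the cover that bounds can always be chosen connected.

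Finally, Theorem \ref{thm:obstruction} says nothing about geodesic embeddings, since the two sides of a hypersurface contribute opposite regulators. We do not know whether any finite cover of the Weeks manifold embeds geodesically.

\end{document}
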